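\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
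\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Rhat}{\widehat{R}}
\newcommand{\cl}{^{\mathrm{cl}}}
\newcommand{\pT}[1]{\textup{(T$_{#1}$)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSU}{PSU}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Higher property (T) for subfactors,\vspace{0.5ex}\\ $\lambda$-lattices and C$^*$-tensor categories of Lie type}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Popa and Vaes proved property~(T) for the standard invariants of type $\SU_q(n)$ with $n \geq 3$ odd, and Arano extended this to all $q$-deformations of higher rank. Property~(T) is the vanishing of cohomology in degree one. We determine the cohomology in all degrees. For every compact connected semisimple Lie group $K$ and $0<q<1$, we list the irreducible unitary representations of $\Rep(K_q)$ with nonzero cohomology, and we compute this cohomology. We deduce that the cohomology of every unitary representation without invariant vectors vanishes below the smallest complex dimension of a flag manifold of $K$, and that this range is optimal. The main tool is an isomorphism, built from the Knizhnik--Zamolodchikov equation, between a completion of the tube algebra and a completion of the Hecke algebra of the complexification of $K$.
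\end{abstract}

\section{Introduction}

Since the work of Jones \cite{Jo82}, a finite index subfactor $N \subset M$ is thought of as the action of a group-like object on a factor. This object, the standard invariant, was axiomatized by Popa as a \emph{$\lambda$-lattice} \cite{Po94}, and Kazhdan's property~(T) was defined for it in \cite{Po99}. Popa and Vaes \cite{PV14} showed that such properties belong to the unitary representation theory of the rigid C$^*$-tensor category $\cC$ of $M$-bimodules generated by $N \subset M$. Their theory was soon reformulated in terms of half-braidings \cite{NY15a} and of Ocneanu's tube algebra \cite{GJ15}.

The main theorem of \cite{PV14}, which relies on \cite{DFY13,Ar14}, displays the familiar contrast between rank one and higher rank. It classifies the representations of the Temperley-Lieb-Jones (TLJ) $\lambda$-lattices and establishes their approximation properties. On the other hand, it gives property~(T) for $\Rep(\SU_q(n))$ and $\Rep(\PSU_q(n))$ when $n \geq 3$ is odd. Property~(T) was then obtained for quantum $G_2$ by C.~Jones \cite{Jo15} and for all simple types of rank at least two by Arano \cite{Ar16}. Further examples were constructed in \cite{VV18}.

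Popa, Shlyakhtenko and Vaes \cite{PSV15} defined the \emph{cohomology} $H^n(\cC,\cK)$ with coefficients in a unitary representation $\cK$, and proved that property~(T) is equivalent to the vanishing of $H^1(\cC,\cK)$ for all $\cK$. For simple Lie groups, it is classical that vanishing persists well beyond degree one \cite{BW00,En79,VZ84}. Bader and Sauer \cite{BS23} call this \emph{higher property~\textup{(T)}} and establish it for lattices. In their terminology, $\cC$ has \emph{property}~\pT{n} if $H^j(\cC,\cK) = 0$ for all $j \leq n$ and all $\cK$ without nonzero invariant vectors. For categories that do not come from groups, the computations in degrees $n \geq 2$ that we are aware of concern special coefficients, as for the $L^2$-Betti numbers \cite{PSV15,KRVV17}, or the rank one case \cite{Bi12,Bi14}.

In this article, we find the exact range of higher property~(T) for all $q$-deformations, by computing their cohomology. Let $K$ be a compact connected semisimple Lie group with maximal torus $T$ and set of simple roots $\Pi$. For $I \subset \Pi$, let $K_I$ be the connected subgroup of $K$ that contains $T$ and has $I$ as its set of simple roots. Put
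$$d_I = \tfrac{1}{2} \dim (K/K_I) \quad\text{and}\quad r(K) = \min \{ d_I \mid I \neq \Pi \} \; .$$
So $r(K)$ is the smallest complex dimension of a flag manifold of $K$. It is the minimum, over the simple factors of $K$, of the following values.
$$\begin{array}{c|cccccccc}
\text{type} & A_l & B_l, C_l \; (l \geq 2) & D_l \; (l \geq 4) & E_6 & E_7 & E_8 & F_4 & G_2 \\ \hline
r & l & 2l-1 & 2l-2 & 16 & 27 & 57 & 15 & 5
\end{array}$$

\begin{letterthm}\label{thm.main}
Let $K$ be a compact connected semisimple Lie group, $0<q<1$ and $\cC = \Rep(K_q)$.
\begin{enumerate}
\item The irreducible unitary representations of $\cC$ with nonzero cohomology are in bijection with the subsets $I \subset \Pi$. The representation $\cK_I$ attached to $I$ satisfies
$$H^n(\cC,\cK_I) \cong H^{n-d_I}(K_I,\C) \quad\text{for all}\;\; n \geq 0 \; ,$$
where the right hand side is the cohomology of the manifold $K_I$.

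\item The category $\cC$ has property~\pT{n} if and only if $n < r(K)$.

\item Let $n \geq 3$ be any integer. If the bimodule category of an extremal subfactor is equivalent with $\Rep(\SU_q(n))$ or $\Rep(\PSU_q(n))$, then its standard invariant has property~\textup{(T)} and property~\pT{n-2}, but not property~\pT{n-1}.
\end{enumerate}
\end{letterthm}

The property~(T) theorems of \cite{PV14,Jo15,Ar16} are the degree one case of Theorem~\ref{thm.main}, and they are not used in its proof. We also compute the reduced cohomology of an arbitrary unitary representation (Theorem~\ref{thm.general}). For an arbitrary module over the tube algebra, we identify the cohomology with a relative Lie algebra cohomology (Corollary~\ref{cor.all-modules}).

Theorem~\ref{thm.main} is the combination of Theorems~\ref{thm.irreducible} and~\ref{thm.higher-T}. Its classical model is the theorem of Enright \cite{En79} and Vogan and Zuckerman \cite{VZ84} for the complexification $G$ of $K$, which we use as an input. That the tube algebra of $\cC$ behaves like the group algebra of $G$ is well known, see \cite{Jos95,Ar14,NY15b,VY17}. The closest result is that of Arano \cite{Ar16}, who matches irreducible representations on both sides and shows, by continuity in $q$, that unitarity is preserved when the parameter is almost real. To compare cohomology, one has to compare the algebras themselves. In Sections~\ref{sec.functor} and~\ref{sec.completion}, we show that they become isomorphic after completion at the trivial central character, through an explicit functor that preserves and reflects unitarity.

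The functor is made from Drinfeld's associator \cite{Dr89}. Associators were applied to infinite dimensional modules by Etingof and Kazhdan \cite{EK08}, and to symmetric pairs in \cite{DNTY17}. The pattern of an isomorphism between completions, and of its realization by monodromy, is known from affine Hecke algebras \cite{Lu89,Ch91}. To pass from irreducible to arbitrary unitary representations, we use Laplacians in the universal C$^*$-algebra, as is done for groups in \cite{BN20}.

\section{\boldmath Cohomology for subfactors and C$^*$-tensor categories}\label{sec.cohomology}

Let $\cC$ be a rigid C$^*$-tensor category with unit object $\eps$. We write $\Hom(X,Y)$ for the morphisms from $X$ to $Y$, $\Tr_X$ for the categorical trace and $d(X) = \Tr_X(1)$. Associators are left out of the notation until Section~\ref{sec.functor}. We recall what we need from \cite{GJ15,PSV15}.

The \emph{tube algebra} of $\cC$ is the $*$-algebra
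$$\cA = \bigoplus_{V,W,X \in \Irr(\cC)} \Hom(X \ot W, V \ot X) \; .$$
For an arbitrary $X \in \cC$, a morphism $f : X \ot W \to V \ot X$ defines the element $[f] = \sum_u (1 \ot u^*) f (u \ot 1)$ of $\cA$, where $u$ runs over isometries from irreducible objects to $X$ with $\sum_u uu^* = 1$. If $g : Y \ot W' \to W \ot Y$, the product is $[f] \, [g] = [(f \ot 1_Y)(1_X \ot g)]$. Taking $X = \eps$, we get orthogonal projections $p_V = [1_V]$, and $p_\eps \cA p_\eps$ is the fusion algebra $\C[\cC]$.

A \emph{module} is a right $\cA$-module $M$ with $M = \bigoplus_V M p_V$. It has \emph{finite multiplicities} if all $M p_V$ are finite dimensional. The trivial module is $\C = \C p_\eps$, on which $X \in \C[\cC]$ acts by $d(X)$. Following \cite{PSV15}, put
$$H^n(\cC,M) = \Ext^n_\cA(\C,M) \quad\text{and}\quad H_n(\cC,M) = \Tor_n^\cA(M,\C) \; .$$
A \emph{unitary representation} of $\cC$ is a nondegenerate right Hilbert $\cA$-module $\cK$. Its cohomology $H^n(\cC,\cK)$ is that of the module $\cK^0$ spanned by the subspaces $\cK p_V$, and $H^0(\cC,\cK) \subset \cK p_\eps$ is the space of \emph{invariant vectors}. The algebra $\cA$ has a universal C$^*$-completion, whose corner at $p_\eps$ is the C$^*$-algebra $C_u(\cC)$ of \cite{PV14}.

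\begin{definition}
The category $\cC$ has \emph{property}~\pT{n} if $H^j(\cC,\cK) = 0$ for all $j \leq n$ and all unitary representations $\cK$ without nonzero invariant vectors. The standard invariant of an extremal subfactor has property~\pT{n} if its bimodule category has it.
\end{definition}

In the subfactor case, the unitary representations of $\cC$ include all SE-correspondences of \cite{PV14}, and $H^n(\cC,\cK)$ is the cohomology of the symmetric enveloping inclusion, see \cite{PSV15}.

Denote by $\cZ$ the category of pairs $(Z,c)$, where $Z$ is an algebraic, possibly infinite, direct sum of objects of $\cC$ and $c$ is a \emph{half-braiding}: a natural family of isomorphisms $c_X : X \ot Z \to Z \ot X$ with $c_{X \ot Y} = (c_X \ot 1)(1 \ot c_Y)$. Such a pair defines a module $M$ by
\begin{equation}\label{eq.module}
M p_V = \Hom(V,Z) \quad\text{and}\quad \xi \cdot [f] = (\Tr_X \ot \id)\bigl(c_X^{-1} (\xi \ot 1) f\bigr) \; .
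\end{equation}
This is an equivalence between $\cZ$ and the category of modules, and we identify the two. Unitary representations correspond to unitary half-braidings. We refer to \cite[Proposition 3.14]{PSV15} and, for the algebraic statement in the case of representation categories, to \cite{NY15b}. The projective module $P_V = p_V \cA$ is characterized by $\Hom_\cZ(P_V,(Z,c)) = \Hom(V,Z)$.

\section{\boldmath Finiteness properties of the tube algebra of $\Rep(K_q)$}\label{sec.finiteness}

From now on, $K$ is a compact connected semisimple Lie group, $0<q<1$ and $\cC = \Rep(K_q)$. We write $V_\mu$ for the irreducible object of highest weight $\mu$. We denote by $\si_{X,Y} : X \ot Y \to Y \ot X$ the standard braiding, normalized as in \eqref{eq.drinfeld} below. Put $R = \C[\cC]$ and let $\fn \subset R$ be the kernel of the dimension function $d : R \to \C$.

For $Y \in \cC$, consider the multiplier $z_Y = \sum_V [\si_{Y,V}]$ of $\cA$. The map $Y \mapsto z_Y$ is additive and multiplicative. If $f : X \ot W \to V \ot X$, naturality of $\si$ gives
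$$(1_V \ot \si_{Y,X}) \, (\si_{Y,V} \ot 1)(1_Y \ot f) = (f \ot 1_Y)(1 \ot \si_{Y,W}) \, (\si_{Y,X} \ot 1_W) \; .$$
Since $[\,\cdot\,]$ is invariant under conjugation by the isomorphism $\si_{Y,X}$, this means that $z_Y [f] = [f] z_Y$. So $\cA$ is an algebra over $R$, and $R$ acts on every module by endomorphisms. By \eqref{eq.module}, this action is given on $(Z,c)$ by
\begin{equation}\label{eq.zY}
z_Y = (\Tr_Y \ot \id)(c_Y^{-1} \si_{Y,Z}) \; .
\end{equation}
On the trivial module, $z_Y = d(Y)$. The action of $R$ on $\Ext^n_\cA$ can be computed in either variable. Therefore,
\begin{equation}\label{eq.wigner}
\fn \cdot H^n(\cC,M) = 0 \quad\text{for every module $M$ and all $n$.}
\end{equation}

For $V,W \in \Irr(\cC)$, let $m(V,W)$ be the dimension of the zero weight space of $V \ot \overline{W}$. The next result is a form of the separation of variables theorem of Joseph and Letzter \cite{JL94}. We include a proof, which follows the idea of Baumann \cite{Ba00}.

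\begin{proposition}\label{prop.finite}
The $R$-module $N = p_V \cA p_W$ is finitely generated and $\dim (N / \fn N) \leq m(V,W)$.
\end{proposition}

\begin{proof}
Put $L = V \ot \overline{W}$, with zero weight space $L_0$. Composing with $\si_{X,V}^{-1}$ and using Frobenius reciprocity, we identify
$$N = \bigoplus_\mu \Hom(V_\mu, V_\mu \ot L) \; .$$
Because $(\si_{Y,V} \ot 1)(1 \ot \si_{X,V}) = \si_{Y \ot X,V}$, the action of $z_Y$ becomes $Y \cdot g = \sum_u (u^* \ot 1)(1_Y \ot g) u$, where the isometries $u$ decompose $Y \ot V_\mu$ into irreducibles.

First assume that $K$ is simply connected. View the objects of $\cC$ as modules over the quantized enveloping algebra, with raising operators $E_\al$, $\al \in \Pi$, and fix unit highest weight vectors $v_\mu \in V_\mu$. For $g : V_\mu \to V_\mu \ot L$, let $\langle g \rangle \in L_0$ be the coefficient of $v_\mu$ in $g(v_\mu)$. By the standard description of tensor product multiplicities (see \cite[Section 23.3]{Lu93}), $g \mapsto \langle g \rangle$ is a bijection onto
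$$L_0^\mu = \{ v \in L_0 \mid E_\al^{\mu(\al^\vee)+1} v = 0 \;\;\text{for all}\;\; \al \in \Pi \} \; .$$
The element $V_\nu \cdot g$ only has components of index $\leq \mu + \nu$ in the dominance order. Its component $g'$ of index $\mu+\nu$ satisfies $\langle g' \rangle = \langle g \rangle$, because the corresponding isometry $u$ can be chosen to map $v_{\mu+\nu}$ to $v_\nu \ot v_\mu$.

Consider the upper global basis of $L$. By \cite[Lemma 5.1.1]{Ka93}, each basis vector $v$ comes with integers $\eps_\al(v) \geq 0$ such that $E_\al^{\eps_\al(v)+1} v = 0$, and such that the divided power $E_\al^{(k)}$ maps the basis vectors with $\eps_\al(v) = k$ to distinct basis vectors. These identities survive specialization at $q$. They imply that $\ker E_\al^k$ is spanned by the basis vectors with $\eps_\al(v) < k$. For a basis vector $v$ of weight zero, define the dominant weight $\mu_v$ by $\mu_v(\al^\vee) = \eps_\al(v)$. Then $L_0^\mu$ is spanned by those $v$ for which $\mu - \mu_v$ is dominant.

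Let $g_v \in \Hom(V_{\mu_v},V_{\mu_v} \ot L)$ satisfy $\langle g_v \rangle = v$. Every $g$ of index $\mu$ is a linear combination of the elements $V_{\mu - \mu_v} \cdot g_v$, up to terms of smaller index. By induction, the $m(V,W)$ elements $g_v$ generate $N$.

In general, let $\widetilde{R}$ and $\widetilde{N}$ be defined in the same way for the universal cover of $K$. They are graded by the dual of the finite group $\pi_1(K)$, with neutral components $R$ and $N$. So $R$ is noetherian, $\widetilde{R}$ is finite over $R$, and $N$ is finitely generated. For a homogeneous $g \in \widetilde{N}$, choose a nonzero object $Y$ of the opposite degree and put $\theta(g) = d(Y)^{-1} \, Y \cdot g \in N/\fn N$. This does not depend on $Y$, since $(\overline{Y} Y') \cdot (Y \cdot g) = (\overline{Y} Y) \cdot (Y' \cdot g)$. It follows that $\theta(X \cdot g) = d(X) \theta(g)$ for all irreducible $X$. The linear map $\theta : \widetilde{N} \to N/\fn N$ is surjective, so that the vectors $\theta(g_v)$ span $N / \fn N$.
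\end{proof}

\begin{proposition}\label{prop.resolution}
The trivial module has a resolution $\cdots \to P_1 \to P_0 \to \C \to 0$ in which $P_0 = P_\eps$ and every $P_n$ is a finite direct sum of modules $P_V$.
\end{proposition}

\begin{proof}
The Hopf algebra $\cO(K_q)$ is noetherian. For simply connected $K$, this is Joseph's theorem \cite[9.2.2]{Jos95}, see also \cite[Theorem I.8.18]{BG02}. The general case follows by passing to the neutral component of a grading. Now $\cZ$ is the category of Yetter-Drinfeld modules over $\cO(K_q)$. By its universal property, $P_V$ is the free Yetter-Drinfeld module $V \ot \cO(K_q)$ of \cite{Bi12}, which is finitely generated over $\cO(K_q)$. So every submodule of a finite direct sum of $P_V$'s is finitely generated, and hence is a quotient of another such sum. The resolution is now constructed inductively.
\end{proof}

\section{Half-braidings on Harish-Chandra modules}\label{sec.functor}

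Let $\fh \subset \fg$ be the complexified Lie algebras of $T \subset K$, and let $x \mapsto x^*$ be the antilinear map on $\fg$ that is $-1$ on the Lie algebra of $K$. Normalize the invariant form such that short roots have square length $2$. For an orthonormal basis $x_j = x_j^*$ of $\fg$, we have the Casimir element $\sum_j x_j^2$ and the tensor $t = \sum_j x_j \ot x_j$.

We first recall Drinfeld's associator. Let $A_0,A_1$ be operators with purely imaginary spectrum on a finite dimensional Hilbert space. On the interval $(0,1)$, the equation
$$\Psi'(x) = \Bigl( \frac{A_0}{x} + \frac{A_1}{x-1} \Bigr) \Psi(x)$$
has unique solutions of the form $\Psi_0(x) = H_0(x) \, x^{A_0}$ and $\Psi_1(x) = H_1(1-x) \, (1-x)^{A_1}$, with $H_0,H_1$ holomorphic on the unit disc and equal to $1$ at the origin. One puts $\Phi(A_0,A_1) = \Psi_1^{-1} \Psi_0$. By uniqueness,
\begin{equation}\label{eq.Phi}
(\Phi(A_0,A_1)^*)^{-1} = \Phi(-A_0^*,-A_1^*) \quad\text{and}\quad \Phi(A_0,A_1+D) = \Phi(A_0,A_1)
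\end{equation}
whenever $D$ has imaginary spectrum and commutes with $A_0$ and $A_1$. If $s,s'$ have real spectrum, then $\Phi_\hbar(s,s') := \Phi(\hbar s,\hbar s')$ is an analytic function of $\hbar \in i\R$. Its Taylor coefficients at $\hbar = 0$ are universal noncommutative polynomials in $s$ and $s'$.

Write $q = e^{\pi i \hbar}$ with $\hbar \in i\R$. We use the theorem of Drinfeld and Kazhdan-Lusztig \cite{Dr89,KL94} in the form given in \cite[Chapter 4]{NT13}: $\Rep(K_q)$ is unitarily braided equivalent with the category of finite dimensional unitary representations of $K$, with associator $(X \ot Y) \ot W \to X \ot (Y \ot W)$ and braiding given by
\begin{equation}\label{eq.drinfeld}
\Phi_\hbar(t_{12},t_{23}) \quad\text{and}\quad \si = \text{flip} \circ q^t \; .
\end{equation}
We work in this model of $\cC$. The objects of $\cZ$ are then locally finite $K$-modules with a half-braiding. Tensor factors are identified by their labels, so that flips are omitted.

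Let $G$ be the complexification of $K$, viewed as a real Lie group. Its complexified Lie algebra is $\fd = \fg \oplus \fg$, with $K$ corresponding to the diagonal. A $(\fd,K)$-module is unitary if it has a $K$-invariant scalar product for which the adjoint of $(x,y)$ is $(y^*,x^*)$. We label the two summands of $\fd$ by $a$ and $b$. If $A,B$ are finite dimensional representations of $K$, then $A \ot B$ is a $(\fd,K)$-module, with $a$ acting on $A$ and $b$ acting on $B$.

Identify the center $\fZ$ of $U(\fg)$ with the Weyl group invariant polynomials on $\fh^*$, in such a way that $\fZ$ acts on $V_\mu$ by evaluation at $\mu + \rho$. Here $\rho$ is half the sum of the positive roots. A character of $\fZ$ is called real if it is evaluation at a point in the real span of the roots.

\begin{definition}
We denote by $\cH$ the category of $(\fd,K)$-modules with finite $K$-multiplicities on which both copies of $\fZ$ only have real eigencharacters.
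\end{definition}

Let $Z \in \cH$ and $X_1,\ldots,X_n \in \cC$. The space $X_1 \ot \cdots \ot X_n \ot Z$ carries commuting actions of $\fg$ labeled by $X_1,\ldots,X_n,a,b$. For a set $S$ of labels, let $C_S$ be the Casimir operator of the sum of the corresponding actions. For disjoint sets $S,S'$, the tensor $t$ acts as
$$t_{S,S'} = \tfrac{1}{2}(C_{S \cup S'} - C_S - C_{S'}) \; ,$$
and the three terms on the right commute. All these operators preserve the isotypic components of the diagonal action of $K$, which are finite dimensional. Functions of them are defined on each of these components separately.

Every $C_S$, and hence every $t_{S,S'}$, has \emph{real spectrum}. This is clear if $S$ contains both or neither of $a,b$, since the action then comes from $K$. Otherwise, it follows from Kostant's theorem \cite{Ko75}: if $\fZ$ acts on a $\fg$-module by evaluation at $\nu$, then its eigencharacters on the tensor product with a finite dimensional $X$ are evaluations at $\nu + \eta$, with $\eta$ a weight of $X$.

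Write $C = C_{\{a,b\}}$ for the Casimir operator of $K$ on $Z$. We can now define invertible operators on $X \ot Z$ by
\begin{equation}\label{eq.c}
\begin{split}
c^0_X &= \Phi_\hbar(t_{a,b},t_{X,b})^{-1} \; q^{-t_{X,b}} \; \Phi_\hbar(t_{X,a},t_{X,b}) \; q^{t_{X,a}} \; \Phi_\hbar(t_{X,a},t_{a,b})^{-1} \; ,\\
c_X &= q^{-C/4} \, c^0_X \, q^{C/4} \; .
\end{split}
\end{equation}
For $Z = A \ot B$, the first formula is the half-braiding $(1_A \ot \si_{B,X}^{-1})(\si_{X,A} \ot 1_B)$ with its associators written out.

We finally compare $R$ with $\fZ$. Let $\fm \subset \fZ$ be the kernel of evaluation at $\rho$. Unless stated otherwise, $\fZ$ acts on $(\fd,K)$-modules through the summand $b$. For $Y \in \cC$, define the function
$$\ch_Y(\nu) = \sum_\eta \dim(Y_\eta) \, q^{2(\eta,\nu)} \quad\text{on}\;\; \fh^* \; ,$$
where $Y_\eta$ are the weight spaces. Then $\ch_Y(\rho) = d(Y)$. The algebra $R$ consists of the Weyl group invariant regular functions on the complexification of $T$. The map $\nu \mapsto q^{2\nu}$ from $\fh^*$ to this torus is locally biholomorphic, and both $\rho$ and $q^{2\rho}$ have trivial stabilizer. So the $\fn$-adic completion $\Rhat$ of $R$ and the $\fm$-adic completion of $\fZ$ are both equal to the ring of formal power series on $\fh^*$ centered at $\rho$, with $Y$ corresponding to $\ch_Y$. In particular,
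\begin{equation}\label{eq.jets}
R/\fn^k \cong \fZ/\fm^k \quad\text{for all}\;\; k \geq 1 \; .
\end{equation}

\begin{theorem}\label{thm.functor}
For every $Z \in \cH$, formula \eqref{eq.c} defines a half-braiding $c$ on the $K$-module $Z$. The functor $\cF : \cH \to \cZ : \cF(Z) = (Z,c)$ has the following properties.
\begin{enumerate}
\item A $K$-submodule of $Z$ is a subobject of $\cF(Z)$ if and only if it is a $\fd$-submodule. The functor $\cF$ is fully faithful.
\item For a given $K$-invariant scalar product on $Z$, the half-braiding $c$ is unitary if and only if the $(\fd,K)$-module $Z$ is unitary.
\item If $\fm^k Z = 0$, then $\fn^k \cF(Z) = 0$ and the actions of $R$ and $\fZ$ correspond under \eqref{eq.jets}.
\end{enumerate}
\end{theorem}

The proof requires two lemmas. The first one reduces identities to the finite dimensional case. By an \emph{expression}, we mean a composition of operators between spaces $X_1 \ot \cdots \ot X_n \ot Z$, each of the form
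$$\Phi_\hbar(t_{S,S'},t_{S',S''})^{\pm 1} \;\; , \quad q^{\pm t_{S,S'}} \quad\text{or}\quad f \ot 1_Z \; ,$$
where $f$ is a $K$-intertwiner that depends analytically on $\hbar$. We regard $Z \in \cH$ and $\hbar \in i\R$ as variables, with $q = e^{\pi i \hbar}$.

\begin{lemma}\label{lem.transfer}
An expression $X \ot Z \to X' \ot Z$ is analytic in $\hbar$ on every isotypic component. Its Taylor coefficients at $\hbar = 0$ are given by elements of $\Hom_\C(X,X') \ot U(\fd)$ that do not depend on $Z$, and these are determined by the values of the expression on the modules $A \ot B$. In particular, two expressions that agree on all $A \ot B$ for all $\hbar$ agree on all $Z \in \cH$ for all $\hbar$.
\end{lemma}

\begin{proof}
The first two claims hold for each factor, because the $t_{S,S'}$ have real spectrum. The finite dimensional representations of $K$ separate the points of $U(\fg)$, so that the modules $A \ot B$ separate the points of $U(\fd) = U(\fg) \ot U(\fg)$. Finally, an analytic function on $i\R$ is determined by its Taylor series at $0$.
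\end{proof}

The second lemma recovers a residue of the differential equation from its monodromy. It is an instance of the uniqueness in the Riemann-Hilbert problem.

\begin{lemma}\label{lem.RH}
Assume that $A_0$, $A_1$ and $A_0 + A_1$ have purely imaginary spectrum, and put $\Phi = \Phi(A_0,A_1)$. A subspace $E$ that is invariant under $A_1$ and $\Phi e^{2\pi i A_0} \Phi^{-1}$ is invariant under $A_0$.
\end{lemma}

\begin{proof}
The operator $2\pi i A_0$ has real spectrum and is therefore a polynomial in its exponential. So $E' = \Phi^{-1} E$ is invariant under $A_0$. We prove that $E' = E$.

Put $k = \dim E$ and let $A_0,A_1$ act on the $k$'th exterior power as derivations. There, $A_0$, $A_1$ and $A_0+A_1$ still have imaginary spectrum. Let $\xi$ span $\wedge^k E'$, so that $\eta = (\wedge^k \Phi) \xi$ spans $\wedge^k E$. We have $A_0 \xi = a_0 \xi$ and $A_1 \eta = a_1 \eta$ with $a_0,a_1 \in i\R$. Since $\Psi_0 = \Psi_1 \Phi$, the function
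$$v(x) = x^{-a_0} (1-x)^{-a_1} \, (\wedge^k \Psi_0(x)) \, \xi$$
satisfies
$$v(x) = (1-x)^{-a_1} \, (\wedge^k H_0(x)) \, \xi = x^{-a_0} \, (\wedge^k H_1(1-x)) \, \eta \; .$$
So $v$ is holomorphic on the union of the open unit discs around $0$ and $1$, with $v(0) = \xi$ and $v(1) = \eta$. Moreover,
$$v'(x) = \Bigl( \frac{A_0 - a_0}{x} + \frac{A_1 - a_1}{x-1} \Bigr) v(x) \; .$$
This equation has no other singularities in $\C$, so that $v$ extends to an entire function. The equation also shows that $v$ has polynomial growth. Hence $v$ is a polynomial, say of degree $m$. Comparing leading coefficients, $m$ is an eigenvalue of $A_0 + A_1 - a_0 - a_1$. Thus $m \in i\R$, so that $m = 0$ and $\xi = \eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.functor}]
The operators $c^0_X$ are $K$-equivariant, invertible, and natural in $X$ and $Z$. With its associators, the half-braiding identity for $c^0$ is an equality of two expressions. It holds for $Z = A \ot B$, and hence for all $Z$ by Lemma \ref{lem.transfer}. Since $q^{C/4}$ is an automorphism of the $K$-module $Z$, also $c$ is a half-braiding.

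1. By naturality in $Z$, a $\fd$-submodule is a subobject. Conversely, let $Z'$ be a subobject of $\cF(Z)$. Since $C$ preserves $Z'$, the subspace $X \ot Z'$ is invariant under $\si_{Z,X} \, c^0_X$. For $Z = A \ot B$, this operator is $\si_{A,X} \si_{X,A} \ot 1_B$, up to associators. So by Lemma \ref{lem.transfer},
$$\si_{Z,X} \, c^0_X = \Phi \, q^{2 t_{X,a}} \, \Phi^{-1} \quad\text{with}\quad \Phi = \Phi_\hbar(t_{X,a},t_{a,b}) \; .$$
We have $C/2 = t_{a,b} + (C_a + C_b)/2$, and $C_a + C_b$ commutes with all operators involved. By \eqref{eq.Phi}, we get that $\Phi = \Phi(A_0,A_1)$ with $A_0 = \hbar \, t_{X,a}$ and $A_1 = \hbar \, C/2$. The sum
$$A_0 + A_1 = \hbar \, \bigl( t_{a,\{X,b\}} + (C_a+C_b)/2 \bigr)$$
has imaginary spectrum as well. We apply Lemma \ref{lem.RH} in each isotypic component of $X \ot Z$. As $\hbar \neq 0$, we find that $X \ot Z'$ is invariant under $t_{X,a}$. Taking for $X$ the adjoint representation, it follows that $Z'$ is invariant under $\fg \oplus 0$. It is invariant under the diagonal, and thus under $\fd$.

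The functor $\cF$ is obviously faithful. It is full, because the graph of a morphism $\cF(Z_1) \to \cF(Z_2)$ is a subobject of $\cF(Z_1 \oplus Z_2)$.

2. Let $Z^\dagger \in \cH$ be the $K$-module $Z$ on which $(x,y)$ acts by the adjoint of the action of $(y^*,x^*)$ on $Z$. These adjoints exist because the multiplicities are finite. The adjoints of the operators $t_{X,a}$, $t_{X,b}$, $t_{a,b}$ for $Z$ are the operators $t_{X,b}$, $t_{X,a}$, $t_{a,b}$ for $Z^\dagger$. Since $\hbar$ is imaginary and $q > 0$, it follows from \eqref{eq.Phi} that $((c^0_X)^*)^{-1}$ is the value at $Z^\dagger$ of the expression
$$\widetilde{c}_X = \Phi_\hbar(t_{a,b},t_{X,a})^{-1} \; q^{t_{X,a}} \; \Phi_\hbar(t_{X,b},t_{X,a}) \; q^{-t_{X,b}} \; \Phi_\hbar(t_{X,b},t_{a,b})^{-1} \; .$$
For the module $A \ot B$, this is the half-braiding $(1_B \ot \si_{X,A})(\si_{B,X}^{-1} \ot 1_A)$ on the object $B \ot A$. The braid relation says that $\si_{B,A}$ intertwines it with $c^0_X$. By Lemma \ref{lem.transfer}, we get that $q^{t_{a,b}} \, \widetilde{c}_X = c^0_X \, q^{t_{a,b}}$ on every module in $\cH$. As above, we may replace $t_{a,b}$ by $C/2$ in this identity. It then says that $(c_X^*)^{-1}$ is the half-braiding of $\cF(Z^\dagger)$. So $c$ is unitary if and only if the identity map is a morphism $\cF(Z) \to \cF(Z^\dagger)$. By~1, this is equivalent to $Z = Z^\dagger$.

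3. Let $Y$ be irreducible. In \eqref{eq.zY}, we may use $c^0$ instead of $c$, because $C$ commutes with all $K$-endomorphisms of $Z$. Then $z_Y$ is an expression, since the partial trace is made of associators, a fixed $K$-invariant unit vector of $\overline{Y} \ot Y$, and the scalar $d(Y)$. For $Z = A \ot V_\mu$, naturality of the braiding and the well known formula for the Hopf link give
$$z_Y = 1_A \ot (\Tr_Y \ot \id)(\si_{V_\mu,Y} \, \si_{Y,V_\mu}) = \ch_Y(\mu+\rho) \, 1 \; .$$
Expand $\ch_Y = \sum_n \hbar^n \zeta_n$. The $\zeta_n$ are invariant polynomials on $\fh^*$, i.e.\ elements of $\fZ$. By Lemma \ref{lem.transfer}, the Taylor coefficients of $z_Y$ are the $\zeta_n$, acting through $b$. In the algebra $\fZ/\fm^k$ of jets at $\rho$, the series $\sum_n \hbar^n \zeta_n$ converges for all $\hbar$ to the jet of $\ch_Y$. By analyticity, $z_Y$ acts as this jet whenever $\fm^k Z = 0$.
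\end{proof}

\section{The completed tube algebra}\label{sec.completion}

The classical counterpart of $P_V$ is the $(\fd,K)$-module $Q_V = U(\fd) \ot_{U(\fg)} V$, induced from the diagonal. Concretely, $Q_V = U(\fg) \ot V$ with
\begin{equation}\label{eq.QV}
(x,y) \cdot (u \ot v) = (yu - ux) \ot v + u \ot xv \; .
\end{equation}
Since $\Hom_{\fd,K}(Q_V,Z) = \Hom_K(V,Z)$, the $Q_V$ are finitely generated projective generators. So the category of $(\fd,K)$-modules is equivalent with the category of modules over the Hecke algebra
$$\cB = \bigoplus_{V,W \in \Irr(\cC)} \Hom_{\fd,K}(Q_W,Q_V) \; .$$
By Kostant's theorem \cite{Ko63}, $U(\fg)$ is the tensor product of $\fZ$ and a $K$-module in which each irreducible representation occurs as many times as the dimension of its zero weight space. Thus, $\Hom_{\fd,K}(Q_W,Q_V) = \Hom_K(W,U(\fg) \ot V)$ is a free $\fZ$-module of rank $m(V,W)$.

Put $\widehat{\cA} = \cA \ot_R \Rhat$ and $\widehat{\cB} = \cB \ot_\fZ \Rhat$.

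\begin{theorem}\label{thm.completion}
There is an isomorphism of $\Rhat$-algebras $\widehat{\cA} \cong \widehat{\cB}$ with the following property. Every $(\fd,K)$-module $Z$ with finite multiplicities and $\fm^k Z = 0$ belongs to $\cH$, and the corresponding $\cA$-module is $\cF(Z)$. In particular, every $\cA$-module with finite multiplicities that is annihilated by $\fn^k$ is isomorphic with $\cF(Z)$ for such a $Z$.
\end{theorem}

\begin{proof}
Write $Q_V^k = Q_V / \fm^k Q_V$ and $P_V^k = P_V / \fn^k P_V$. The multiplicity of $W$ in $Q_V^k$ equals $m(V,W) \dim(\fZ/\fm^k)$. By \eqref{eq.QV}, the summand $a$ acts on $Q_V^k$ as on the tensor product of $V$ with a module annihilated by $\fm^k$. So \cite{Ko75} implies that $Q_V^k \in \cH$. A module $Z$ as in the theorem is a sum of quotients of the $Q_V^k$, and thus belongs to $\cH$.

The canonical $K$-map $V \to Q_V^k$ defines a morphism $P_V \to \cF(Q_V^k)$. By Theorem \ref{thm.functor}.3, it factors through a morphism
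$$\pi_V^k : P_V^k \to \cF(Q_V^k) \; .$$
By Theorem \ref{thm.functor}.1, the image of $\pi_V^k$ is a $\fd$-submodule. It contains $V$, so that $\pi_V^k$ is surjective.

The multiplicity space of $W$ in $P_V^k$ is $N / \fn^k N$, where $N = p_V \cA p_W$. By Proposition \ref{prop.finite} and Nakayama's lemma, it is generated by $m(V,W)$ elements over the local ring $R/\fn^k$. By \eqref{eq.jets}, its dimension is at most $m(V,W) \dim(\fZ/\fm^k)$. Hence $\pi_V^k$ is an isomorphism.

Because $\cF$ is fully faithful, we obtain algebra isomorphisms
$$\cB/\fm^k \cB = \bigoplus_{V,W} \Hom_{\fd,K}(Q_W^k,Q_V^k) \; \cong \; \bigoplus_{V,W} \Hom_\cZ(P_W^k,P_V^k) = \cA / \fn^k \cA \; .$$
They are linear over \eqref{eq.jets} and compatible when $k$ varies. They match the modules of $Z$ and $\cF(Z)$, since $\cF$ also identifies $\Hom_{\fd,K}(Q_V^k,Z)$ with $\Hom_\cZ(P_V^k,\cF(Z))$. For fixed $V,W$, the summands of $\cA$ and $\cB$ are finitely generated over $R$, resp.\ $\fZ$. Taking inverse limits in each summand therefore gives $\widehat{\cA} \cong \widehat{\cB}$.
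\end{proof}

For an arbitrary $\cA$-module $M$, we can now view $M \ot_R \Rhat$ as a $\widehat{\cB}$-module, and hence as a $\cB$-module. We denote by $M\cl$ the resulting $(\fd,K)$-module. For $Z$ as in Theorem \ref{thm.completion}, we have $\cF(Z)\cl \cong Z$. In particular, the trivial modules correspond.

\begin{corollary}\label{cor.all-modules}
For every $\cA$-module $M$ and all $n \geq 0$, we have
$$H^n(\cC,M) \cong H^n(\fd,K;M\cl) \; .$$
Moreover, $H^n(\cC,M) \cong H_{\dim K - n}(\cC,M)$, and these spaces are zero for $n > \dim K$.
\end{corollary}

\begin{proof}
Take $P_\bullet$ as in Proposition \ref{prop.resolution}. Since $\Rhat$ is flat over $R$, the complex $P_\bullet \ot_R \Rhat$ is a projective resolution of $\C$ over $\widehat{\cA}$. Since the $P_n$ are finitely generated projective,
$$\Hom_\cA(P_\bullet,M) \ot_R \Rhat = \Hom_{\widehat{\cA}}(P_\bullet \ot_R \Rhat, M \ot_R \Rhat) \; .$$
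Using \eqref{eq.wigner}, flatness and Theorem \ref{thm.completion}, we get that
$$H^n(\cC,M) = H^n(\cC,M) \ot_R \Rhat \cong \Ext^n_{\widehat{\cA}}(\C,M \ot_R \Rhat) \cong \Ext^n_{\widehat{\cB}}(\C,M\cl) \; .$$
Tensoring a projective resolution of $\C$ over $\cB$ with $\Rhat$ shows that the last space equals $\Ext^n_\cB(\C,M\cl)$. This is the relative Lie algebra cohomology $H^n(\fd,K;M\cl)$, see \cite[Chapter I]{BW00}.

In the same way, flat base change gives $H_n(\cC,M) \cong \Tor_n^{\widehat{\cA}}(M \ot_R \Rhat,\C) \cong \Tor_n^\cB(M\cl,\C)$, which is $H_n(\fd,K;M\cl)$. The remaining claims are Poincar\'e duality for $(\fd,K)$, see \cite[Chapter III]{KV95}, because $\dim (G/K) = \dim K$.
\end{proof}

\section{\boldmath Higher property~(T) for $\lambda$-lattices of type $K_q$}\label{sec.higher-T}

We use the following theorem of Enright \cite{En79}, which is the case of complex groups in \cite{VZ84}. Up to isomorphism, the irreducible unitary $(\fd,K)$-modules with nonzero cohomology are pairwise nonisomorphic modules $Z_I$, indexed by the subsets $I \subset \Pi$. The module $Z_\Pi$ is trivial, and
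\begin{equation}\label{eq.enright}
H^n(\fd,K;Z_I) \cong H^{n-d_I}(K_I,\C) \; .
\end{equation}
In the notation of \cite{VZ84}, $Z_I$ is the module $A_{\mathfrak{q}}$ with $L \cap K = K_I$, and the right hand side of \eqref{eq.enright} appears as the space of invariant exterior forms on the Lie algebra of $K_I$. The modules $Z_I$ have finite multiplicities and trivial infinitesimal character. By Theorem \ref{thm.functor}.2, $\cF(Z_I)$ defines a unitary representation of $\cC$, which we denote by $\cK_I$.

\begin{theorem}\label{thm.irreducible}
The $\cK_I$ are irreducible and pairwise inequivalent, and $H^n(\cC,\cK_I) \cong H^{n-d_I}(K_I,\C)$. All other irreducible unitary representations of $\cC$ have zero cohomology in every degree.
\end{theorem}

\begin{proof}
The first sentence follows from Theorem \ref{thm.functor}.1, Corollary \ref{cor.all-modules} and \eqref{eq.enright}.

Let $\cK$ be an irreducible unitary representation and let $p$ be a finite sum of distinct projections $p_V$. Then $\cK p$ is zero or an irreducible representation of $p \cA p$. By Schur's lemma, the central elements $z_Y p$ act as scalars. So $R$ acts on $\cK^0$ by a character. By Proposition \ref{prop.finite}, $p \cA p$ then acts through a finite dimensional algebra, and $\cK p$ is finite dimensional.

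Assume that $H^n(\cC,\cK) \neq 0$. By \eqref{eq.wigner}, the above character is $d$, so that $\fn \cK^0 = 0$. By Theorem \ref{thm.completion}, $\cK^0 \cong \cF(Z)$ with $Z \in \cH$ and $\fm Z = 0$. By Theorem \ref{thm.functor}, $Z$ is irreducible and unitary. By Corollary \ref{cor.all-modules}, it has nonzero cohomology. So $Z \cong Z_I$ for some $I$, and $\cK \cong \cK_I$.
\end{proof}

We turn to arbitrary unitary representations $\cK$. Write the modules of Proposition \ref{prop.resolution} as spaces of column vectors $P_n = e_n \cA^{k_n}$, where $e_n$ is a diagonal matrix of projections $p_V$. The map $P_{n+1} \to P_n$ is left multiplication by a matrix $D_n = e_n D_n e_{n+1}$ over $\cA$. So $H^n(\cC,\cK)$ is the cohomology of the complex of Hilbert spaces $\cK^{k_n} e_n$, with bounded differentials $\xi \mapsto \xi D_n$. The \emph{reduced cohomology} $\overline{H}^n(\cC,\cK)$ is the quotient of the cocycles by the closure of the coboundaries. Put $D_{-1} = 0$ and
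$$\Delta_n = D_n D_n^* + D_{n-1}^* D_{n-1} \in e_n M_{k_n}(\cA) e_n \; .$$
As for any complex of Hilbert spaces, $\overline{H}^n(\cC,\cK)$ is the kernel of $\Delta_n$ on $\cK^{k_n} e_n$. Also, $\Delta_n$ is invertible there if and only if $H^n(\cC,\cK) = 0$ and the coboundaries of degree $n+1$ form a closed subspace.

\begin{theorem}\label{thm.general}
Let $\cK$ be any unitary representation of $\cC$ and $n \geq 0$.
\begin{enumerate}
\item We have $\overline{H}^n(\cC,\cK) \cong \bigoplus_{I \subset \Pi} \Hom_\cA(\cK_I,\cK) \ot H^{n-d_I}(K_I,\C)$.
\item The operator $\Delta_n$ is invertible on $\cK^{k_n} e_n$ if and only if $H^{n-d_I}(K_I,\C) = 0$ for every $I$ such that $\cK_I$ is weakly contained in $\cK$. In that case, $H^n(\cC,\cK) = 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Let $\cK' \subset \cK$ be the closure of the submodule of vectors in $\cK^0$ that are annihilated by $\fn$. Take $\xi \in \ker \Delta_n$ and $z \in \fn$. Then $\xi z \in \ker \Delta_n$, because $z$ is central. By \eqref{eq.wigner}, $\xi z$ is also a coboundary. So $\xi z = 0$, and the entries of $\xi$ belong to $\cK'$. By Theorem \ref{thm.irreducible}, it now suffices to show that $\cK'$ is a direct sum of irreducible representations.

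Let $\cL \subset \cK'$ be a nonzero subrepresentation and take $V$ with $\cL p_V \neq 0$. By Proposition \ref{prop.finite}, $p_V \cA p_V$ acts on $\cL p_V$ through a finite dimensional C$^*$-algebra. Choose a minimal nonzero invariant subspace $\cL_0 \subset \cL p_V$. The subrepresentation $\cL_1$ generated by $\cL_0$ satisfies $\cL_1 p_V = \cL_0$. An operator in its commutant is determined by its restriction to $\cL_0$, and is therefore scalar. So every nonzero subrepresentation of $\cK'$ contains an irreducible one, as required.

2. Let $\cA_\cK$ be the separated completion of $\cA$ for the operator seminorm on $\cK$. Its irreducible representations are the irreducible unitary representations of $\cC$ that are weakly contained in $\cK$. A positive element of a unital C$^*$-algebra fails to be invertible if and only if it has nonzero kernel in some irreducible representation. The irreducible representations of $e_n M_{k_n}(\cA_\cK) e_n$ are the nonzero spaces $\cL^{k_n} e_n$, with $\cL$ an irreducible representation of $\cA_\cK$. By~1, the kernel of $\Delta_n$ on such a space is nonzero precisely when $\cL \cong \cK_I$ with $H^{n-d_I}(K_I,\C) \neq 0$.
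\end{proof}

\begin{theorem}\label{thm.higher-T}
The category $\cC = \Rep(K_q)$ has property~\pT{n} if and only if $n < r(K)$.

If $r(K) \geq 2$, then $\cC$ has property~\textup{(T)} in the sense of \cite{PV14}, and every unitary representation $\cK$ without nonzero invariant vectors satisfies
$$H^n(\cC,\cK) = 0 \quad\text{for}\;\; n < r(K) \;\;\text{and for}\;\; n > \dim K - r(K) \; .$$
Both bounds are optimal.
\end{theorem}

\begin{proof}
The manifold $K_I$ is compact, connected and orientable, of dimension $\dim K - 2 d_I$. By Theorem \ref{thm.irreducible}, the cohomology of $\cK_I$ is concentrated in the degrees between $d_I$ and $\dim K - d_I$, and it is nonzero in both of these. Choosing $I \neq \Pi$ with $d_I = r(K)$, we see that \pT{r(K)} fails and that the bounds cannot be improved. Since \pT{0} always holds, we may now assume that $r(K) \geq 2$.

Because $K$ is semisimple, $H^1(K,\C) = 0$. So no $\cK_I$ has cohomology in degree one. By Theorem \ref{thm.general}, $\Delta_1$ is invertible in the universal representation. It is the sum of the positive elements $D_0^* D_0$ and $D_1 D_1^*$, whose product is zero. So the nonzero spectrum of $D_0^* D_0$, and thus of $\Delta_0 = D_0 D_0^* \in C_u(\cC)$, is bounded away from $0$.

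Let $p \in C_u(\cC)$ be the spectral projection of $\Delta_0$ at $0$. In every unitary representation, $p$ is the projection onto the invariant vectors. So $p \neq 0$ and $X p = d(X) p$ for all $X \in \cC$. By \cite[Proposition 5.5]{PV14}, the existence of such a projection is equivalent to property~(T).

If $\cK$ has no nonzero invariant vectors, then $p$ acts as zero on $\cK$. Hence, the trivial representation $\cK_\Pi$ is not weakly contained in $\cK$. The other $\cK_I$ have no cohomology in the stated degrees, and the result follows from Theorem \ref{thm.general}.
\end{proof}

Since $r(\SU(n)) = r(\PSU(n)) = n-1$, this completes the proof of Theorem \ref{thm.main}. It also shows that the properties \pT{n} are all different for standard invariants.

\begin{corollary}
For every $n \geq 1$ and every $\lambda^{-1} > (n+2)^2$, there is an irreducible subfactor of index $\lambda^{-1}$ whose standard invariant has property~\pT{n}, but not property~\pT{n+1}.
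\end{corollary}

\begin{proof}
Choose $0<q<1$ such that the defining representation of $\SU_q(n+2)$ has quantum dimension $\lambda^{-1/2}$. As recalled in \cite[Remark 8.2]{PV14}, there is an irreducible subfactor of index $\lambda^{-1}$ with bimodule category $\Rep(\PSU_q(n+2))$. Now apply Theorem \ref{thm.higher-T}.
\end{proof}

\section{Concluding remarks}

\begin{enumerate}
\item For $K = \SU(n)$ or $\PSU(n)$, the subsets $I \subset \Pi$ correspond to the ordered decompositions $n = n_1 + \cdots + n_k$ into positive integers. Theorem \ref{thm.irreducible} becomes
$$\sum_j \dim H^j(\cC,\cK_I) \, x^j = \frac{x^{d_I}}{1+x} \; \prod_{i=1}^k \prod_{m=1}^{n_i} (1+x^{2m-1}) \quad\text{with}\quad d_I = \sum_{i<i'} n_i n_{i'} \; .$$
The case $K = \PSU(2)$ is that of the TLJ $\lambda$-lattice with $\lambda^{-1} = (q+q^{-1})^2 > 4$. It has exactly two irreducible unitary representations with nonzero cohomology. The trivial one has Poincar\'e polynomial $1+x^3$, in agreement with \cite{Bi14}. The other one has Poincar\'e polynomial $x+x^2$.

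\item If $K$ has no simple factor of type $A_1$ or $A_2$, Theorem \ref{thm.general} gives $H^1(\cC,\cK) = H^2(\cC,\cK) = 0$ for \emph{all} unitary representations $\cK$. In degree three, invariant vectors must be excluded, because $H^3(K,\C) \neq 0$.

\item Theorem \ref{thm.main} remains valid if the associator of $\Rep(K_q)$ is twisted by a normalized unitary $3$-cocycle on the dual $\Gamma$ of the center of $K$. Indeed, since $\Gamma$ is abelian, every object of $\cZ$ is the direct sum of its $\Gamma$-homogeneous components. Only the neutral component contributes to the cohomology, and half-braidings on it are not affected by the twist. For $C_u(\cC)$, this invariance is De Commer's observation in \cite[Section 10]{PV14}. By \cite{Jor14}, it follows that every nonamenable rigid C$^*$-tensor category with the fusion rules of $\SU(n)$ has \pT{n-2} and not \pT{n-1}.

\item The assumption $q \neq 1$ is necessary, since $\Rep(K)$ is amenable and infinite and thus fails property~(T). Also, our argument for the invertibility of $\Delta_n$ is not quantitative: it gives no explicit lower bound for the spectral gaps.
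\end{enumerate}

\end{document}
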